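\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{{\bf Fano moduli spaces in\\ Donaldson-Thomas theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Nklt}{Nklt}
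\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Zero}{Zero}

\begin{document}
\maketitle

\begin{abstract}
Moduli spaces of stable objects on a Calabi-Yau 3-fold can be very
singular, but they carry a virtual canonical bundle. We prove that the
basic theorems on Fano manifolds hold for them, and for all d-critical
loci, with no assumption on the singularities. A connected projective
d-critical locus with anti-ample virtual canonical bundle is rationally
chain connected and simply connected, and it satisfies a
Chevalley-Warning congruence. The same holds for the fibers of any
contraction which is negative for the virtual canonical bundle. We apply
this to quivers with arbitrary potentials, and to the spaces of bound
states created by wall-crossing on a Calabi-Yau 3-fold.
\end{abstract}

\section{Introduction}
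\subsection{Motivation}
The Donaldson-Thomas (DT) invariants of a complex projective Calabi-Yau
3-fold $X$ count semistable objects in $D^b(\Coh(X))$. They jump at walls
in the space of stability conditions, because on one side of a wall
stable objects bind together to form new ones. The jump is computed by
the formulas of Joyce-Song~\cite{JS} and Kontsevich-Soibelman~\cite{KS}.
About the spaces of bound states themselves, we know the following.
\begin{itemize}
\item {\bf Around the conifold point~\cite{Tcon}:} the sheaf $\oO_X$ binds
to sheaves $E$ of dimension at most one. In the basic examples the bound
states are complexes $\oO_X^{\oplus r}\to E$ which are injective on global
sections. Toda's wall-crossing factor $(1-(-1)^nx)^n$ is the generating
series of the signed Euler characteristics of the Grassmannians
$\mathrm{Gr}(r,n)$.
\item {\bf At an arbitrary wall~\cite{Tquiv}, \cite{Tbir}:} the bound states
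are stable nilpotent representations of a quiver with a potential. Their
moduli space is cut out by non-linear equations, over whose singularities
one has no control.
\end{itemize}
Toda asked in~\cite{Tcon} what DT theory looks like away from the large
volume limit, and later proposed to view wall-crossing as a minimal model
program~\cite{Tbir}. In such a program, the fibers of the contractions
should behave like Fano varieties, as Grassmannians do.
\begin{question}\label{Q}
{\bf Do the theorems on Fano varieties hold for the singular moduli spaces
of DT theory, and in particular for spaces of bound states?}
\end{question}
We give a positive answer for rational chain connectedness, the
fundamental group, the Hodge type and the number of points over finite
fields.

\subsection{Fano d-critical loci}
A moduli space $M$ of stable objects on $X$ is a \textit{d-critical locus}
in the sense of Joyce~\cite{Joy}, \cite{BBJ}. Locally it is the critical
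locus of a function on a smooth variety $U$, and the bundles
$\omega_U^{\otimes2}$ glue to the \textit{virtual canonical bundle} $K_M$
on $M^{\rm red}$. Our main result is as follows.

\begin{thm}\label{intro1}{\bf [Theorem~\ref{main}]}
Let $M$ be an algebraic d-critical locus and $\pi\colon M\to A$ a morphism.
Let $Y$ be a connected component of a fiber of $\pi$, with its reduced
structure. Suppose that $Y$ is projective and $K_M^{-1}|_Y$ is ample.

(i) Any two points of $Y$ are joined by a chain of rational curves in $Y$.

(ii) $Y$ is simply connected.

(iii) We have $\gr_F^0H^j(Y,\CC)=0$ for all $j>0$.

(iv) $Y$ has a model over a finitely generated ring $R\subset\CC$ such that,
for every homomorphism $R\to\mathbb{F}_q$ to a finite field of
characteristic $p$,
\begin{align*}
\sharp Y(\mathbb{F}_q)\equiv1\pmod p.
\end{align*}
\end{thm}

When $A$ is a point, this describes every connected projective d-critical
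locus with $K_M^{-1}$ ample. No orientation or derived enhancement is
assumed. The irreducible components of $Y$ may be non-normal and have
different dimensions. They need not be rationally connected, so chains are
necessary in (i).

The proof cuts $Y$ into normal strata by means of the Hodge filtration on
vanishing cycles. On the normalized closure of a stratum, the class
$K_M/2$ is a log canonical class, up to an arbitrarily small ample error.
The essential point is that the non-klt locus is \textit{exactly} the
boundary of the stratum. The connectedness theorem of Koll\'ar and
Shokurov then controls how the strata are attached to each other. It shows
that just one stratum is compact, and that $Y$ inherits its properties
from this stratum.

\subsection{Bound states}
Let $v$ be a primitive numerical class, and $\sigma$ a general point of a
wall for $v$ on which the Euler form $\chi$ does not vanish. Let $\sigma^+$
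lie on the \textit{positive side} of the wall, where a class $u$ has
smaller phase than $v$ when $\chi(u,v)>0$. The precise setting is in
Subsection~\ref{sub:wall}. The spaces of bound states are the fibers of
the contraction
\begin{align}\label{contr}
M_{\sigma^+}(v)\to M_\sigma(v).
\end{align}

\begin{thm}\label{intro2}{\bf [Theorem~\ref{wall}]}
Every connected component of a fiber of (\ref{contr}) has the properties
(i)--(iv). If $M_{\sigma^+}(v)\to\overline{M}$ is the Stein factorization,
it induces isomorphisms on $\CH_0\otimes\QQ$ and on the fundamental groups
of all connected components.
\end{thm}

This follows from a statement for all quivers with potential
(Theorem~\ref{quiver}). Our results concern moduli spaces, and they do not
compute new values of DT invariants. We do not treat strictly semistable
objects, or the negative side of a wall.

\subsection{Relation to existing works}
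For Fano manifolds, (i) is the theorem of Campana~\cite{Cam} and
Koll\'ar-Miyaoka-Mori~\cite{KMM}, and a stronger form of (iv) is due to
Esnault~\cite{Esn}. Parts (i) and (ii) were extended to klt pairs by
Zhang~\cite{Zha}, Hacon-McKernan~\cite{HM} and Takayama~\cite{Tak}.
Fujino~\cite{Fuj} proved chain connectedness for quasi-log schemes, modulo
the locus where they are worse than log canonical. Simple connectedness in
the semi-log canonical case is proved in~\cite{FL}. Our induction over
strata is modeled on the quasi-log theory. The difference is that
Theorem~\ref{intro1} has no excluded locus.

The birational geometry of d-critical loci was introduced by
Toda~\cite{Tbir}. For acyclic quivers, where there is no potential, Fano
moduli spaces were constructed by Franzen-Reineke-Sabatini~\cite{FRS}.

Our strata are defined by Saito's microlocal $V$-filtration~\cite{Sa94},
\cite{Sa16}. Near each of its points, a stratum of $M$ is a center of
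minimal exponent in the sense of Schnell-Yang~\cite{SY}. They proved that
these centers are normal with rational singularities, and the use of the
strict support decomposition in Lemma~\ref{ideals} follows them. The
passage from a Hodge bundle to a boundary divisor in
Proposition~\ref{adj} follows Kawamata's proof of
subadjunction~\cite{Ka98}.

\subsection{Notation and convention}
Schemes are separated and of finite type over $\CC$, and varieties are
integral. Fundamental groups refer to the classical topology. The zero set
of an ideal sheaf $I$ is written $\Zero(I)$. A \textit{pair} $(Z,\Delta)$
consists of a normal variety and an effective $\QQ$-divisor with
$K_Z+\Delta$ being $\QQ$-Cartier. Its non-klt locus $\Nklt(Z,\Delta)$ is the
zero set of the multiplier ideal $\jJ(Z,\Delta)$.

\section{Stratifications of d-critical loci}
This section constructs the strata and proves an adjunction formula on
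their closures. No positivity of $K_M$ is assumed here.

\subsection{Critical charts}
A d-critical locus $M$ is covered by \textit{charts} $(U,f)$. Here $U$ is a
smooth variety, $\Crit(f)$ is identified with an open subscheme $M\cap U$
of $M$, and $f$ vanishes on $\Crit(f)^{\rm red}$. We only use charts with $U$
affine, $\omega_U$ trivial and $f\neq0$. This can be arranged by shrinking
$U$ and adding the square of a new variable. We need the following facts
from~\cite[Sections~2.3, 2.4]{Joy}.
\begin{itemize}
\item Around a common point, two charts can be shrunk and then embedded
into a third chart.
\item Let $(U,f)\hookrightarrow(U',f')$ be an embedding of codimension $r$.
Around each point of $M\cap U$ there are \'etale morphisms
\begin{align}\label{normal}
U'\longleftarrow U''\longrightarrow U\times\mathbb{A}^r
\end{align}
such that $f'=f+z_1^2+\cdots+z_r^2$ on $U''$, and the two maps from the
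critical locus in $U''$ to $M$ agree. We call (\ref{normal}) a
\textit{normal form}.
\item On each chart, $K_M$ is identified with the restriction of
$\omega_U^{\otimes2}$. In a normal form, $\theta^{\otimes2}$ corresponds to
$(\theta\wedge dz_1\wedge\cdots\wedge dz_r)^{\otimes2}$ for
$\theta\in\omega_U$.
\end{itemize}

\subsection{Hodge modules}
We use left $\dD$-modules with increasing filtrations $F$. By a
\textit{Hodge module} on $U$ we mean the filtered $\dD$-module obtained from a
polarizable pure Hodge module by taking an eigenspace of an automorphism
of finite order, and shifting $F$ by an integer. We recall the facts that
we use. They are due to Saito~\cite{Sa88}, \cite{Sa91}, except for (H3).
For complex coefficients, see also~\cite{SS}.

\medskip

{\bf (H1)} A Hodge module $\mM$ is canonically a finite direct sum of Hodge
modules $\mM_Z$ with strict support in subvarieties $Z\subset U$. The lowest
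non-zero step of $F$ on $\mM_Z$ is a torsion free $\oO_Z$-module.

\medskip

Suppose now that $\mM$ has strict support $Z$ and $F_{-1}\mM=0\neq F_0\mM$. On
a smooth dense open subset $Z_0\subset Z$, it comes from a polarizable
variation of Hodge structure $\hH$ with quasi-unipotent local monodromy.
There we have
\begin{align*}
F_0\mM\otimes\omega_U=\omega_{Z_0}\otimes\eE,
\end{align*}
where $\eE\subset\hH$ is the smallest non-zero step of the Hodge filtration.

Let $D$ be a prime divisor on a normal birational model of $Z$. For
$a\in\QQ$, let $\hH^a$ be the Deligne extension at the generic point of $D$
whose residue has eigenvalues in $[a,a+1)$. For a non-zero rational section
$e$ of $\eE$, set
\begin{align*}
\ord_D(e)=\max\{a: e\in\hH^a\}\in\QQ.
\end{align*}
We have $\ord_D(ge)=\ord_D(g)+\ord_D(e)$ for a rational function $g$. Under a
finite cover, the order is multiplied by the ramification index.

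\medskip

{\bf (H2)} Let $\rho\colon\widetilde Z\to Z$ be a resolution which is an
isomorphism over $Z_0$, such that $\widetilde Z\setminus Z_0$ is a simple
normal crossing divisor. A rational section $\eta\otimes e$ of
$\omega_{Z_0}\otimes\eE$ is a section of $F_0\mM\otimes\omega_U$ over an open set
$O\subset Z$ if and only if
\begin{align*}
\ord_D(\eta)+\ord_D(e)>-1
\end{align*}
for all prime divisors $D$ in $\rho^{-1}(O)$.

\medskip

{\bf (H3)} Suppose that $\eE$ has rank one. On a smooth projective
compactification of $Z_0$ with simple normal crossing boundary, the
$\QQ$-divisor $\sum_D\ord_D(e)D$ is nef. Indeed, on a finite cover with
unipotent local monodromy it becomes a divisor of the canonical extension
of $\eE$. This is nef by the semipositivity theorem~\cite{Ka81}, \cite{Bru}.

\medskip

{\bf (H4)} Let $h$ be a function on $U$ with $h|_Z\neq0$. Let
$\mM_h=\mM[\partial_t]$ be the direct image under the graph of $h$, filtered
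so that $F_{-1}\mM_h=0$ and $F_0\mM_h=F_0\mM$. Let $V$ be its $V$-filtration,
with $N=\partial_tt-\alpha$ nilpotent on $\gr_V^\alpha$. Then
\begin{align*}
F_0\mM\subset V^{>0},\qquad F_0\mM\cap V^{>1}=hF_0\mM.
\end{align*}
Let $W$ be the monodromy filtration of $N$, centered at zero. For
$0<\alpha\le1$, the modules $\gr_k^W\gr_V^\alpha\mM_h$ with the induced
filtration $F$ are Hodge modules. These constructions depend only on
$h|_Z$. They commute with \'etale pull-backs and with direct images under
closed embeddings.

\medskip

{\bf (H5)} For a chart $(U,f)$, let $B_f=\oO_U[\partial_t,\partial_t^{-1}]$, with
$F_pB_f=\bigoplus_{j\le p}\oO_U\partial_t^j$. It carries the microlocal
$V$-filtration~\cite{Sa94}, \cite[Section~1]{Sa16}, \cite[Section~1]{MSS}.
This filtration is decreasing and discretely indexed by $\QQ$, and
$\partial_t$ maps $F_pV^\alpha$ bijectively onto $F_{p+1}V^{\alpha-1}$. We put
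\begin{align*}
\gG_f^\alpha=\gr_V^\alpha B_f,\qquad I^\alpha=\gr_0^FV^\alpha B_f\subset\oO_U.
\end{align*}
Up to a shift of $F$, the module $\gG_f^\alpha$ underlies an eigenspace of
the vanishing cycles of $f$. In particular it is supported on $\Crit(f)$,
its filtration $F$ is bounded below, and each $\gr_k^W\gG_f^\alpha$ is a Hodge
module. We have $I^\alpha=\oO_U$ for $\alpha\le0$, and
\begin{align}\label{shift}
\gr_p^F\gG_f^\alpha\cong I^{\alpha+p}/I^{>\alpha+p}.
\end{align}
For $x\in\Crit(f)$, the largest $\alpha$ with $I_x^\alpha=\oO_{U,x}$ is the
\textit{minimal exponent} $\alpha_x$. It satisfies $0<\alpha_x\le\dim U/2$.

\subsection{Hodge strata}
For a filtered $\dD$-module $\mM$ on $U$, we write
$\mM[\partial_z]=\mM[\partial_{z_1},\dots,\partial_{z_r}]$ for its direct image
in $U\times\mathbb{A}^r$. It is filtered by giving each $\partial_{z_i}$
degree one.

\begin{defi}\label{def:str}
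Let $Z^\circ\subset M$ be an irreducible locally closed subset with closure
$Z$. We call it a \textit{Hodge stratum} if it is equipped with the
following data for each chart $(U,f)$ meeting $Z$.
\begin{itemize}
\item A Hodge module $\mM_U$ with strict support $Z\cap U$ and
$F_{-1}\mM_U=0$.
\item An identification of $F_0\mM_U$ with an ideal of $\oO_{Z\cap U}$ whose
zero set is $(Z\setminus Z^\circ)\cap U$.
\end{itemize}
For every normal form (\ref{normal}), we require the pull-backs of
$\mM_{U'}$ and $\mM_U[\partial_z]$ to $U''$ to be isomorphic as filtered
$\dD$-modules, by an isomorphism which is the identity on these ideals.

A \textit{Hodge stratification} of a closed subset $Y\subset M$ is a chain of
closed subsets $\emptyset=Y_0\subset Y_1\subset\cdots\subset Y_n=Y$ such that
every $Y_i\setminus Y_{i-1}$ is a Hodge stratum.
\end{defi}

No cocycle condition is imposed on the isomorphisms, and this is why no
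orientation will be needed. All our strata come from the next lemma.

\begin{lem}\label{ideals}
Let $I'\subset I\subset\oO_U$ be ideals, and $\mM$ a Hodge module with an
isomorphism $\gr_0^F\mM\cong I/I'$. Suppose that $F_{-1}\mM$ vanishes on
$U\setminus\Zero(I)$. Let $Z^\circ$ be a connected component of
$\Zero(I')\setminus\Zero(I)$, with closure $Z$. Then $Z$ is irreducible,
$F_{-1}\mM_Z=0$, and the composition
\begin{align}\label{symbol}
F_0\mM_Z=\gr_0^F\mM_Z\subset I/I'\to\oO_Z
\end{align}
is an isomorphism onto an ideal with zero set $Z\setminus Z^\circ$.
\end{lem}
\begin{proof}
Put $U^\circ=U\setminus\Zero(I)$, and consider the summands $\mM_S$ whose
support $S$ meets $U^\circ$. By (H1), we have $F_{-1}\mM_S=0$ on all of $U$,
and $F_0\mM_S$ is a torsion free $\oO_S$-module, possibly zero. On $U^\circ$,
\begin{align*}
\oO_U/I'\cong\bigoplus_SF_0\mM_S.
\end{align*}
A non-zero cyclic module over a local ring is indecomposable. So through
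each point of $\Zero(I')\cap U^\circ$ there passes exactly one $S$ with
$F_0\mM_S\neq0$, and $\oO_U/I'=\oO_S$ near this point. Hence $Z$ is one of
these $S$, and (\ref{symbol}) is an isomorphism over $Z^\circ$.

The map (\ref{symbol}) is injective, since its source is torsion free. Its
image lies in $I\oO_Z$, so it vanishes on $Z\cap\Zero(I)=Z\setminus Z^\circ$.
\end{proof}

\subsection{Construction of the strata}
For a chart $(U,f)$, let $I_k^\alpha\subset I^\alpha$ be the preimage of
\begin{align*}
\gr_0^FW_k\gG_f^\alpha\subset\gr_0^F\gG_f^\alpha=I^\alpha/I^{>\alpha}.
\end{align*}
As $k$ grows these ideals increase from $I^{>\alpha}$ to $I^\alpha$, and
\begin{align}\label{quot}
I_k^\alpha/I_{k-1}^\alpha=\gr_0^F\gr_k^W\gG_f^\alpha.
\end{align}
They commute with \'etale pull-backs. Their behavior under the addition of
a square is given by the following lemma, which is proved in
Section~\ref{sec:tech}.

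\begin{lem}\label{TS}
There is a filtered isomorphism
$\gG_f^\alpha[\partial_z]\cong\gG_{f+z^2}^{\alpha+1/2}$ which preserves $W$.
Setting $z=0$ maps the ideal $I_k^{\alpha+1/2}$ of $f+z^2$ onto the ideal
$I_k^\alpha$ of $f$, compatibly with this isomorphism and with (\ref{quot}).
\end{lem}

\begin{prop}\label{exist}
Every d-critical locus $M$ has a Hodge stratification.
\end{prop}
\begin{proof}
For $x\in M\cap U$, let $k_x$ be the least $k$ such that $I_k^{\alpha_x}$ is
the unit ideal at $x$. Put
\begin{align*}
\lambda(x)=(\alpha_x-\dim U/2,\,-k_x)\in\QQ\times\mathbb{Z},
\end{align*}
and order the values lexicographically. By Lemma~\ref{TS} and the normal
forms, $\lambda(x)$ does not depend on the chart. The function $\lambda$
takes finitely many values. For $c=(\alpha-\dim U/2,-k)$ we have, inside
$M\cap U$,
\begin{align*}
\{\lambda<c\}=\Zero(I_k^\alpha),\qquad\{\lambda\le c\}=\Zero(I_{k-1}^\alpha).
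\end{align*}
So these subsets are closed in $M$.

Outside $\Zero(I_k^\alpha)$ we have $I^\alpha=\oO_U$, and then (\ref{shift})
gives $F_{-1}\gG_f^\alpha=0$. Thus Lemma~\ref{ideals} applies to
$I_{k-1}^\alpha\subset I_k^\alpha$ and $\gr_k^W\gG_f^\alpha$. It shows that every
connected component of $\{\lambda=c\}$ is irreducible, and it supplies the
data of Definition~\ref{def:str}. The compatibility with normal forms
follows from Lemma~\ref{TS}, since the decomposition in (H1) is canonical.
Listing the components in order of increasing $c$ gives the required chain.
\end{proof}

Next we pass to the fibers of a morphism.

\begin{prop}\label{cut}
If a closed subset $Y\subset M$ has a Hodge stratification and
$h\in H^0(M,\oO_M)$, then $Y\cap\{h=0\}$ has a Hodge stratification.
\end{prop}
\begin{proof}
Let $Z^\circ$ be a stratum of $Y$. If $h|_Z=0$, we keep it. Otherwise we take
a chart, extend $h$ to $U$, and apply (H4) to $\mM=\mM_U$. Put
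$\jJ=F_0\mM\subset\oO_{Z\cap U}$. The ideals $\jJ\cap V^\alpha$ satisfy
\begin{align*}
(\jJ\cap V^\alpha)/(\jJ\cap V^{>\alpha})=F_0\gr_V^\alpha\mM_h.
\end{align*}
We take $0<\alpha\le1$ and refine by $W$, as above. This gives a finite chain
of ideals descending from $\jJ$ to $h\jJ$. Its successive quotients are
$F_0\gr_k^W\gr_V^\alpha\mM_h$, and $F_{-1}$ vanishes on each of these Hodge
modules.

By (H4) and Definition~\ref{def:str}, the ideals and Hodge modules with a
given index $(\alpha,k)$ correspond to each other in normal forms. Hence the
zero sets of the ideals glue to a chain of closed subsets of $Z$, running
from $Z\setminus Z^\circ$ to
\begin{align*}
(Z\setminus Z^\circ)\cup(Z\cap\{h=0\}).
\end{align*}
Apply Lemma~\ref{ideals} to the preimages of the ideals in $\oO_U$. It shows
that the connected components of the successive differences are Hodge
strata. We replace $Z^\circ$ by these strata, in the order of the chain.

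The boundary of a new stratum lies in the union of the earlier new strata
and $(Z\setminus Z^\circ)\cap\{h=0\}$. So doing this for all strata of $Y$
gives a Hodge stratification of $Y\cap\{h=0\}$.
\end{proof}

\subsection{Adjunction on the closure of a stratum}
\begin{prop}\label{adj}
Let $Z^\circ$ be a Hodge stratum whose closure $Z$ is projective, and let
$\nu\colon Z^\nu\to Z$ be the normalization. Then $\nu$ is an isomorphism
over $Z^\circ$. For every ample $\QQ$-divisor $H$ on $Z^\nu$, there is a pair
$(Z^\nu,\Delta)$ with
\begin{align*}
K_{Z^\nu}+\Delta\sim_\QQ\tfrac12\nu^*K_M+H,\qquad
\Nklt(Z^\nu,\Delta)=\nu^{-1}(Z\setminus Z^\circ).
\end{align*}
\end{prop}
\begin{proof}
Cover $Z$ by finitely many charts which meet it. Choose a smooth dense open
subset $Z_0\subset Z^\circ$, contained in all of them, on which every $\mM_U$
comes from a variation of Hodge structure $\hH_U$. The identification in
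Definition~\ref{def:str} gives isomorphisms
\begin{align}\label{gen}
\omega_{Z_0}\otimes\eE_U\cong\omega_U|_{Z_0}.
\end{align}
In particular $\eE_U$ has rank one. Take a projective resolution
$\mu\colon\widetilde Z\to Z^\nu$ which is an isomorphism over $Z_0$, with
$\widetilde Z\setminus Z_0$ a simple normal crossing divisor. Put
$\rho=\nu\circ\mu$.

\medskip

{\bf Step 1.} \textit{The boundary on $\widetilde Z$.}
Fix non-zero rational sections $\kappa$ of $K_M|_Z$ and $\eta$ of
$\omega_{\widetilde Z}$. By (\ref{gen}), we can write
$\kappa/\eta^{\otimes2}=g\,e^{\otimes2}$, with $g$ a rational function and $e$ a
rational section of $\eE_U$. For a prime divisor $D\subset\widetilde Z$, set
\begin{align}\label{mD}
m_D=\tfrac12\ord_D(g)+\ord_D(e).
\end{align}
This number is independent of the choice of $g$ and $e$. By
Lemma~\ref{indep} below, it is also independent of the chart. We define
\begin{align*}
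P=\sum_Dm_DD,\qquad B=\tfrac12\dv(\rho^*\kappa)-\dv(\eta)-P.
\end{align*}
The divisor $P$ is nef by (H3). The divisor $B=\sum b_DD$ is supported
outside $Z_0$ by (\ref{gen}), and
\begin{align}\label{KBP}
K_{\widetilde Z}+B+P\sim_\QQ\tfrac12\rho^*K_M.
\end{align}

{\bf Step 2.} \textit{The coefficients of $B$.}
In a chart, let $\theta$ generate $\omega_U$, and write $\theta=\eta\otimes e$ by
(\ref{gen}). For $D$ meeting $\rho^{-1}(Z\cap U)$, the definitions give
\begin{align*}
b_D=-\ord_D(\eta)-\ord_D(e).
\end{align*}
By (H2), a rational function $g$ belongs to the ideal $\jJ=F_0\mM_U$ exactly
when $\ord_D(g)>b_D-1$ for all $D$ over the open set in question. In other
words, over $Z\cap U$,
\begin{align*}
\jJ=\nu_*\jJ',\qquad\jJ'=\mu_*\oO_{\widetilde Z}(-\lfloor B\rfloor).
\end{align*}
Thus $\jJ$ is a module over $\nu_*\oO_{Z^\nu}$. It equals $\oO_Z$ on $Z^\circ$,
so $Z^\circ$ is normal.

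Since $\nu$ is affine, we have $\jJ'=\jJ\cdot\oO_{Z^\nu}$. Hence $\jJ'$ is an
ideal of $\oO_{Z^\nu}$ with zero set $\nu^{-1}(Z\setminus Z^\circ)$. The
inclusion $\jJ'\subset\oO_{Z^\nu}$ forces $b_D\ge0$ when $D$ is not
$\mu$-exceptional. Also, $\jJ'$ contains $1$ at a point if and only if the
point lies on no $\mu(D)$ with $b_D\ge1$. We conclude that
\begin{align}\label{coef}
\mu_*B\ge0,\qquad\bigcup_{b_D\ge1}\mu(D)=\nu^{-1}(Z\setminus Z^\circ).
\end{align}

{\bf Step 3.} \textit{The divisor $\Delta$.}
As $\mu^*H$ is nef and big, there is an effective $\QQ$-divisor $G$ such that
$\mu^*H-\varepsilon G$ is ample for all small rational $\varepsilon>0$. Then
$P+\mu^*H-\varepsilon G$ is ample. Represent it by $C/m$, where $m$ is large
and divisible and $C$ is a general member of the corresponding very ample
linear system. Put
\begin{align*}
B'=B+\varepsilon G+C/m,\qquad\Delta=\mu_*B'.
\end{align*}
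The support of $B$ has simple normal crossings. So for small $\varepsilon$,
the non-klt locus of $(\widetilde Z,B')$ is the union of the $D$ with
$b_D\ge1$. By (\ref{KBP}),
\begin{align*}
K_{\widetilde Z}+B'\sim_\QQ\mu^*(\tfrac12\nu^*K_M+H).
\end{align*}
Pushing forward, we see that $K_{Z^\nu}+\Delta$ is $\QQ$-Cartier with the
asserted class, and that its pull-back is $K_{\widetilde Z}+B'$. Now
(\ref{coef}) shows that $\Delta$ is effective and has the asserted non-klt
locus.
\end{proof}

Step 1 relied on the next lemma, whose proof is also in
Section~\ref{sec:tech}.

\begin{lem}\label{indep}
The number (\ref{mD}) does not depend on the chart.
\end{lem}

\section{Fano d-critical loci}
\subsection{A single stratum}
We first collect the properties of log Fano pairs that we need.

\begin{lem}\label{fano}
Let $(Z,\Delta)$ be a projective pair with $-(K_Z+\Delta)$ ample. Put
$\jJ=\jJ(Z,\Delta)$ and $\Sigma=\Nklt(Z,\Delta)$.

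(a) If $\Sigma=\emptyset$, then $H^j(Z,\oO_Z)=0$ for $j>0$, and $Z$ is
rationally chain connected.

(b) If $\Sigma\neq\emptyset$, then $H^j(Z,\jJ)=0$ for all $j$, the set $\Sigma$
is connected, and every point of $Z$ is joined to $\Sigma$ by a chain of
rational curves.
\end{lem}
\begin{proof}
The Nadel vanishing theorem~\cite[Theorem~9.4.17]{Laz} gives $H^j(Z,\jJ)=0$
for $j>0$. Hence $\CC=H^0(\oO_Z)\to H^0(\oO_Z/\jJ)$ is surjective, and $\Sigma$
is connected. If $\Sigma\neq\emptyset$, we also have $H^0(Z,\jJ)=0$.

The statements on rational curves follow from~\cite[Theorem~1.14]{Fuj}; see
also~\cite{HM}. That theorem says that $Z$ is rationally chain connected if
the pair is log canonical. Otherwise, every point is joined by a chain of
rational curves to the non-log canonical locus, which lies in $\Sigma$.
\end{proof}

The proof of the following statement is postponed to Section~\ref{sec:tech}.

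\begin{lem}\label{pione}
In case (a) of Lemma~\ref{fano}, the variety $Z$ is simply connected. In
case (b), the map $\pi_1(\Sigma)\to\pi_1(Z)$ is surjective.
\end{lem}

\subsection{Attaching the strata}
\begin{thm}\label{main}
Let $M$ be a d-critical locus and $Y$ a reduced connected component of a
fiber of a morphism $\pi\colon M\to A$. If $Y$ is projective and
$K_M^{-1}|_Y$ is ample, then $Y$ has the properties (i)--(iv) of
Theorem~\ref{intro1}.
\end{thm}
\begin{proof}
We may assume that $A$ is affine, so the fiber is the zero set of finitely
many functions on $M$. By Propositions~\ref{exist} and~\ref{cut}, it has a
Hodge stratification. Keeping the strata which lie in $Y$, we obtain
\begin{align*}
\emptyset=Y_0\subset Y_1\subset\cdots\subset Y_n=Y,\qquad
Z_i^\circ=Y_i\setminus Y_{i-1}.
\end{align*}
Let $\nu_i\colon Z_i^\nu\to Y_i$ be the normalization of the closure of
$Z_i^\circ$. Proposition~\ref{adj}, applied with $H=-\frac14\nu_i^*K_M$, gives
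a pair $(Z_i^\nu,\Delta_i)$ such that $-(K_{Z_i^\nu}+\Delta_i)$ is ample and
\begin{align*}
\Sigma_i:=\Nklt(Z_i^\nu,\Delta_i)=\nu_i^{-1}(Y_{i-1}),\qquad
Z_i^\nu\setminus\Sigma_i\cong Z_i^\circ.
\end{align*}
As a topological space, $Y_i$ is therefore the push-out
\begin{align}\label{push}
Y_i=Y_{i-1}\cup_{\Sigma_i}Z_i^\nu.
\end{align}

If $\Sigma_i$ is empty, the step (\ref{push}) adds a connected component.
If $\Sigma_i$ is not empty, it is connected by Lemma~\ref{fano}, so the
number of components does not change. Thus the number of components never
decreases. Since $Y$ is connected, every $Y_i$ with $i\ge1$ is connected, and
\begin{align*}
\Sigma_1=\emptyset,\qquad\Sigma_i\neq\emptyset\quad(i\ge2).
\end{align*}

(i) By Lemma~\ref{fano}, $Y_1$ is rationally chain connected. For $i\ge2$,
every point of $Y_i$ is joined to $Y_{i-1}$ by a chain of rational curves.
The claim follows by induction.

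(ii) By Lemma~\ref{pione}, $Y_1$ is simply connected. For $i\ge2$, the pair of
spaces $(Z_i^\nu,\Sigma_i)$ can be triangulated, so the van Kampen theorem
applies to (\ref{push}) and gives
\begin{align*}
\pi_1(Y_i)=\pi_1(Y_{i-1})*_{\pi_1(\Sigma_i)}\pi_1(Z_i^\nu).
\end{align*}
By Lemma~\ref{pione} this is a quotient of $\pi_1(Y_{i-1})$, so it is trivial
by induction.

(iii) Put $\jJ_i=\jJ(Z_i^\nu,\Delta_i)$. The extension by zero of the constant
sheaf on $Z_i^\circ$ maps to $\jJ_i^{\rm an}$. This gives a factorization
\begin{align*}
H_c^j(Z_i^\circ,\CC)\to H^j(Z_i^\nu,\jJ_i)\to\gr_F^0H_c^j(Z_i^\circ,\CC)
\end{align*}
of the natural surjection; see~\cite[Section~4]{Kov}. By Lemma~\ref{fano},
the last group vanishes unless $(i,j)=(1,0)$. We conclude by the long exact
sequences of mixed Hodge structures for $Y_{i-1}\subset Y_i$.

(iv) Give $\Sigma_i$ the scheme structure defined by $\jJ_i$. Spread out all
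the schemes and morphisms above over a finitely generated ring $R$. After
localizing $R$, the isomorphisms
\begin{align*}
H^*(Y_1,\oO)=\CC,\qquad H^*(Z_i^\nu,\oO)\cong H^*(\Sigma_i,\oO)\quad(i\ge2)
\end{align*}
have their analogues on every fiber. For a projective scheme $S$ over
$\mathbb{F}_q$, the number $\sharp S(\mathbb{F}_q)$ is congruent modulo $p$ to
the alternating trace of Frobenius on $H^*(S,\oO_S)$, by~\cite{Ful}. Hence
$\sharp Y_1(\mathbb{F}_q)\equiv1$, and $\sharp Z_i^\circ(\mathbb{F}_q)\equiv0$ for
$i\ge2$. Summing over $i$ proves the claim.
\end{proof}

\subsection{Contractions}
\begin{cor}\label{contraction}
Let $\pi\colon M\to A$ be a projective surjective morphism with connected
fibers, where $M$ is a d-critical locus and $K_M^{-1}$ is $\pi$-ample. Then
$\pi$ induces isomorphisms on $\CH_0\otimes\QQ$ and on the fundamental groups
of all connected components.
\end{cor}
\begin{proof}
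A covering space of $M$ is trivial on each fiber by Theorem~\ref{main}. As
$\pi$ is proper, it is trivial over the preimage of a neighborhood of each
point of $A$. The fibers are connected, so the covering descends uniquely to
$A$. Thus $M$ and $A$ have equivalent categories of covering spaces.

All points of a fiber have the same class in $\CH_0(M)$. Sending a point of
$A$ to this class defines a map $s$ on zero-cycles. Let $C\to A$ be a finite
morphism from a smooth curve, and $g$ a rational function on $C$. Some finite
cover $C'\to C$, say of degree $m$, lifts to $M$. Then $m\cdot s(\dv g)$ is the
push-forward of $\dv(g|_{C'})$, so it vanishes. Hence $s$ induces an inverse
to $\pi_*$ on $\CH_0\otimes\QQ$.
\end{proof}

\section{Examples}
\subsection{Quivers with potential}
Let $Q$ be a finite quiver, possibly with loops and oriented cycles. Let $w$
be a potential, i.e. a finite linear combination of cycles. For dimension
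vectors $d$ and $e$, put
\begin{align*}
\theta_d(e)=\sum_{(i\to j)\in Q}(d_ie_j-e_id_j).
\end{align*}
A representation of dimension $d$ is \textit{$\theta_d$-(semi)stable} if
$\theta_d(e)>0$ (resp.~$\ge0$) for the dimension vector $e$ of each non-zero
proper subrepresentation. This is the canonical stability of~\cite{FRS}.

\begin{thm}\label{quiver}
Suppose that all $\theta_d$-semistable representations of $Q$ of dimension
$d$ are stable. Consider the moduli space of $\theta_d$-stable
representations which satisfy the relations $\partial w=0$ and have a given
semisimplification. Each of its connected components has the properties
(i)--(iv).
\end{thm}
\begin{proof}
Let $\mathrm{Rep}$ be the vector space of representations of dimension $d$,
with the action of $G=\prod_i\mathrm{GL}(d_i)/\CC^*$. By King~\cite{King}, the
stable quotient $U$ is smooth, and projective over the affine quotient $A$.
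The latter parameterizes semisimple representations. The semi-invariants of
the character
\begin{align*}
g\mapsto\prod_{(i\to j)\in Q}\det(g_j)^{d_i}\det(g_i)^{-d_j}
\end{align*}
define a relatively ample line bundle on $U$. This character is the
determinant of the action on $\mathrm{Rep}$, and the adjoint representation
of $G$ has trivial determinant. So this line bundle is $\omega_U^{-1}$.

The function $f=\mathrm{tr}\,w$ is pulled back from $A$, and $\Crit(f)$ is
defined by $\partial w=0$. Given $a\in A$, subtract $f(a)$ from $f$ and remove
the fibers of $f$ over the other critical values. Then $M=\Crit(f)$ is a
d-critical locus with $K_M=\omega_U^{\otimes2}|_{M^{\rm red}}$. We apply
Theorem~\ref{main} to the fiber of $M\to A$ over $a$.
\end{proof}

For instance, take $a$ arrows $1\to2$, $b$ arrows $2\to3$ and $c$ arrows
$3\to1$, with $c<a<b$. Let $d=(1,1,1)$ and let $w$ be cubic. The stable
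nilpotent representations form the zero set of $c$ arbitrary bilinear forms
on $\PP^{a-1}\times\PP^{b-1}$. So even in this case, the spaces in
Theorem~\ref{quiver} can be reducible and of excess dimension.

\subsection{Bound states on a Calabi-Yau 3-fold}\label{sub:wall}
Let $X$ be a smooth projective Calabi-Yau 3-fold, $v$ a primitive numerical
class and $\sigma$ a Bridgeland stability condition. Let
$\sigma^+$, with central charge $Z^+$, be a sufficiently close stability
condition which lies on no wall for $v$. As in~\cite{Tbir}, we work with
stability conditions for which the proper good moduli spaces in
(\ref{contr}) exist. For the existence of stability conditions and of their
moduli spaces, see~\cite{Li}, \cite{LLL}.

We make two assumptions.
\begin{itemize}
\item The classes of the stable factors of the objects in $M_\sigma(v)$ lie
in a lattice $\Lambda$ of rank two, and $\chi|_\Lambda\neq0$.
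\item The linear form $u\mapsto\mathrm{Im}\bigl(Z^+(v)\overline{Z^+(u)}\bigr)$
on $\Lambda$ is a positive multiple of $u\mapsto\chi(u,v)$.
\end{itemize}
The rank condition holds at a general point of a wall. The two linear forms
both vanish at $v$, so they are always proportional. Thus the second
assumption only selects a side of the wall.

\begin{thm}\label{wall}
Under these assumptions, the conclusions of Theorem~\ref{intro2} hold.
\end{thm}
\begin{proof}
A point of $M_\sigma(v)$ is a polystable object $\bigoplus_iE_i^{\oplus d_i}$.
Let $Q$ be the quiver with $\dim\Ext^1(E_i,E_j)$ arrows from $i$ to $j$. We use
Toda's analytic neighborhood theorem~\cite[Section~6]{Tbir}, which
extends~\cite{Tquiv}. It provides a convergent potential $w$ on $Q$, such
that the reduced fiber of (\ref{contr}) is the moduli space of nilpotent
representations of dimension $d$ which satisfy $\partial w=0$ and are stable
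for the central charges $Z^+(E_i)$.

A nilpotent representation is annihilated by all paths of length at least
$\sum d_i$. So we may truncate $w$ to a finite sum. By Serre duality, the
class $u=\sum e_i[E_i]$ satisfies
\begin{align*}
\chi(u,v)=\theta_d(e).
\end{align*}
By the second assumption, stability for $Z^+$ is therefore
$\theta_d$-stability.

Suppose that $\theta_d(e)=0$ for some $0<e<d$. Then $u$ is proportional to $v$,
hence an integer multiple of $v$. This is impossible, since the
$\sigma$-mass of $u$ is positive and smaller than that of $v$. So
semistability implies stability, and Theorem~\ref{quiver} gives (i)--(iv).

The proof of Corollary~\ref{contraction} uses only properness and the
properties (i), (ii) of the fibers. Hence it applies to the Stein
factorization of (\ref{contr}).
\end{proof}

\subsection{Zero loci and Lagrangian intersections}
Let $S$ be a smooth projective variety, and $\eE$ a globally generated vector
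bundle such that $(\omega_S\otimes\det\eE)^{-1}$ is ample. A section $u$ of $\eE$
defines a function $f$ on the total space $U$ of $\eE^\vee$. The fiber over the
origin of
\begin{align*}
\Crit(f)\subset U\to H^0(S,\eE)^\vee
\end{align*}
is the zero set of $u$, and $\omega_U|_S=\omega_S\otimes\det\eE$. So every connected
component of the zero set has the properties (i)--(iv), whatever its
dimension. For equations in a projective space, (iv) is the congruence of
Chevalley and Warning.

This example shows that the statement of Theorem~\ref{main} is sharp in
several ways. A cone with a large enough vertex over any projective variety
occurs as such a zero set, so the singularities of $Y$ are unrestricted up to
smooth factors. The cone in $\PP^3$ over a smooth plane cubic occurs, and it
is not rationally connected. The plane cubic itself shows that ampleness
cannot be replaced by nefness.

Finally, let $L_1$ and $L_2$ be smooth Lagrangian subvarieties of an
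algebraic symplectic manifold. Their intersection is a d-critical locus
whose virtual canonical bundle is the restriction of
$\omega_{L_1}\otimes\omega_{L_2}$, by~\cite{BBJ}. Hence every projective connected
component of $L_1\cap L_2$ on which this bundle is anti-ample has the
properties (i)--(iv).

\section{Some technical lemmas}\label{sec:tech}
\subsection{Proof of Lemma~\ref{TS}}
\begin{proof}
We use the Thom-Sebastiani theorem of
Maxim-Saito-Sch\"urmann~\cite[Theorems~1.2, 2.2]{MSS}. For functions $f$ and $g$
in separate variables, consider the multiplication
\begin{align*}
B_f\boxtimes B_g\to B_{f+g},\qquad
a\partial_t^i\boxtimes b\partial_t^j\mapsto ab\,\partial_t^{i+j}.
\end{align*}
The theorem says that it induces filtered isomorphisms and equalities of
ideals
\begin{align*}
\bigoplus_{0\le\beta<1}\gG_f^{\gamma-\beta}\boxtimes\gG_g^\beta\cong\gG_{f+g}^\gamma,\qquad
I^\gamma(f+g)=\sum_\beta I^{\gamma-\beta}(f)\,I^\beta(g).
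\end{align*}
The operator $\partial_tt$ on $B_{f+g}$ is induced by the sum of the
corresponding operators on the factors. So the same is true for $N$.

For $g=z^2$, only $\beta=1/2$ contributes to the direct sum. The module
$\gG_g^{1/2}=\CC[\partial_z]$ is generated by the class of $1\in F_0B_g$, and $N$
acts on it as zero. This gives the isomorphism of the lemma. It commutes
with $N$, so it preserves $W$.

We have $I^\beta(g)=\oO$ for $\beta\le1/2$, and $I^\beta(g)\subset(z)$ otherwise.
Hence setting $z=0$ maps $I^{\alpha+1/2}(f+g)$ onto $I^\alpha(f)$, and
$I^{>\alpha+1/2}(f+g)$ onto $I^{>\alpha}(f)$. Finally,
\begin{align*}
\gr_0^F\bigl(W_k\gG_f^\alpha[\partial_z]\bigr)
=\bigoplus_{j\ge0}\bigl(\gr_{-j}^FW_k\gG_f^\alpha\bigr)\partial_z^j.
\end{align*}
The leading term of $\partial_z^j\cdot1\in B_g$ is $(-2z)^j\partial_t^j$. So the
summands with $j>0$ are killed by setting $z=0$, and the summand with $j=0$
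maps identically to $I_k^\alpha/I^{>\alpha}$. This proves the remaining
assertions.
\end{proof}

\subsection{Proof of Lemma~\ref{indep}}
\begin{proof}
The number $m_D$ depends only on the generic fiber of the filtered connection
$\hH_U$, and on the section $\kappa/\eta^{\otimes2}$ of $\eE_U^{\otimes2}$. So we may
shrink the charts around a point of $Z_0$. It is then enough to compare the
two charts of an embedding $U\hookrightarrow U'$.

Choose a normal form (\ref{normal}) around this point, and let $Z''$ be a
component of the preimage of $Z$ in $U''$. Its function field is a finite
extension of $\CC(Z)$. The right $\dD$-module associated with
$\mM_U[\partial_z]$ is the direct image of $\mM_U\otimes\omega_U$. Under this
identification, $m\otimes\theta$ corresponds to
$m\otimes(\theta\wedge dz_1\wedge\cdots\wedge dz_r)$.

By Definition~\ref{def:str} and Kashiwara's equivalence, the pull-backs of
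$\hH_U$ and $\hH_{U'}$ to the generic point of $Z''$ are therefore isomorphic
as filtered connections. Through (\ref{gen}), this isomorphism induces
\begin{align*}
\theta\mapsto\theta\wedge dz_1\wedge\cdots\wedge dz_r.
\end{align*}
The square of this map is the gluing map of $K_M$. Hence the two sections
defined by $\kappa/\eta^{\otimes2}$ correspond to each other.

Now take a prime divisor over $D$ on the normalization of $\widetilde Z$ in
$\CC(Z'')$. The two sections have the same order along it. Dividing by the
ramification index, we find that the two values of $m_D$ agree.
\end{proof}

\subsection{Proof of Lemma~\ref{pione}}
\begin{proof}
We adapt the argument of Campana and Koll\'ar for rationally connected
manifolds. Put $\Sigma'=\Sigma$ in case (b), and let $\Sigma'$ be a point of $Z$
in case (a). By Lemma~\ref{fano}, the set $\Sigma'$ is connected, and every point
of $Z$ is joined to it by a chain of rational curves.

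Such chains form countably many algebraic families, and $Z$ is not a countable
union of proper subvarieties. So there are a smooth variety $T$ and morphisms
$u_1,\dots,u_r\colon\PP^1\times T\to Z$ such that
\begin{align*}
u_1(0,T)\subset\Sigma',\qquad u_j(\infty,\cdot)=u_{j+1}(0,\cdot),
\end{align*}
and $u_r(\infty,\cdot)\colon T\to Z$ is dominant. A path from $0$ to $\infty$ in
$\PP^1$ shows that $u_1(0,\cdot)$ and $u_r(\infty,\cdot)$ are homotopic.

For a dominant morphism of normal varieties, the image of the fundamental
group has finite index~\cite[Chapter~2]{Kol}. It follows that the image of
$\pi_1(\Sigma')$ has finite index $m$ in $\pi_1(Z)$. Let $q\colon Z'\to Z$ be the
corresponding connected finite \'etale cover. Lemma~\ref{fano} applies also
to $(Z',q^*\Delta)$, whose non-klt locus is $q^{-1}(\Sigma)$.

In case (a), we obtain $1=\chi(\oO_{Z'})=m\chi(\oO_Z)=m$. In case (b), the
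covering $q^{-1}(\Sigma)\to\Sigma$ has a section by the choice of $q$, and it is
connected by Lemma~\ref{fano}. So $m=1$ in this case as well.
\end{proof}

\end{document}
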